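\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bv}{\mathbf{v}}

\begin{document}
\title[Affine lattices and Weyl's law]{Decoupling on the space of affine lattices and Weyl's law for balls and spherical shells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the remainder in the two-term Weyl law for the Dirichlet or Neumann Laplacian on any ball or spherical shell in $\R^d$, $d\ge2$, is $O_\epsilon(\mu^{d-2+57/92+\epsilon})$. This lowers the known exponent for balls. For shells it also removes the rationality assumption that was needed to go below $2/3$.

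The proof rests on an estimate for rounding error sums with a general phase, which also gives the exponent $57/184=0.30978\cdots$ in the Gauss circle problem. The main new tool is a weighted twelfth moment bound on the space of affine lattices, obtained from decoupling for the twisted cubic and the invariance of Haar measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathscr D\subset\R^d$, $d\ge2$, be a bounded smooth domain, and let $\mathscr N_{\mathscr D}(\mu)$ be the number of Dirichlet or Neumann eigenvalues of the Laplacian on $\mathscr D$ that do not exceed $\mu^2$. Define the Weyl remainder $\mathscr R_{\mathscr D}$ by
\begin{equation}\label{weyl}
\mathscr N_{\mathscr D}(\mu)=\frac{\omega_d}{(2\pi)^d}|\mathscr D|\mu^d\mp\frac{\omega_{d-1}}{4(2\pi)^{d-1}}|\partial\mathscr D|\mu^{d-1}+\mathscr R_{\mathscr D}(\mu).
\end{equation}
Here $\omega_k$ is the volume of the $k$-dimensional unit ball, and the upper sign always belongs to the Dirichlet condition. By Ivrii's theorem \cite{Iv}, $\mathscr R_{\mathscr D}(\mu)=o(\mu^{d-1})$ if the periodic billiard trajectories have measure zero.

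Much more is known for the ball and the spherical shell
\[
\mathbb B=\{x\in\R^d:|x|<R\},\qquad \mathbb S=\{x\in\R^d:r<|x|<R\},\qquad 0<r<R,
\]
where separation of variables leads to a planar lattice point problem. The bounds take the form $O_\epsilon(\mu^{d-2+\kappa+\epsilon})$. For the disk, $\kappa=2/3$ is due to Kuznetsov and Fedosov \cite{KF} and Colin de Verdi\`ere \cite{CdV}, and a smaller exponent was first found by Guo, Wang and Wang \cite{GWW}. Huxley's exponent $131/208$ from the circle problem \cite{Hux} was carried over to disks and certain annuli in \cite{GMWW}, and to balls in \cite{Guo}. The best bounds so far are those of Guo, Jiang, Wang and Yang \cite{GJWY}. Building on Li and Yang \cite{LY}, they obtained $\kappa=0.628966\cdots$ for balls and for shells with $\pi^{-1}\arccos(r/R)\in\mathbb Q$. For all other shells their exponent is $2/3$.

The circle problem has since advanced. Measured in terms of the radius, the exponent was lowered to $209/335$ by Cen, Gao, Zhang and Zhang \cite{CGZZ} and to $293/470=0.623404\cdots$ by Wang \cite{Wang}. Their arguments use the explicit form of the reciprocal phase attached to the circle. We obtain a smaller exponent, for general phases. Throughout the paper
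\[
\kappa=\frac{57}{92}=0.619565\cdots.
\]

\begin{theorem}\label{main}
Let $d\ge2$, $0<r<R$ and $\epsilon>0$. For both the Dirichlet and the Neumann condition,
\[
\mathscr R_{\mathbb B}(\mu)=O_\epsilon\big(\mu^{d-2+\kappa+\epsilon}\big)\qquad\text{and}\qquad
\mathscr R_{\mathbb S}(\mu)=O_\epsilon\big(\mu^{d-2+\kappa+\epsilon}\big).
\]
\end{theorem}

\begin{remark}
For balls, $\kappa$ cannot be replaced by a number below $1/2$, by Eswarathasan, Polterovich and Toth \cite{EPT}. It is asked in \cite{GJWY} whether $1/2$ is admissible. We do not settle that question.
\end{remark}

Theorem \ref{main} follows from an estimate for sums of $\psi(x)=x-\lfloor x\rfloor-1/2$.

\begin{theorem}\label{round}
Let $1\le M\le\mu$, and let $f$ be a smooth real function on an interval $I^*$ of length $M$ such that
\begin{equation}\label{hyp}
|f''|\asymp(\mu M)^{-1/2},\qquad |f^{(i)}|\lesssim_i\mu^{-1/2}M^{3/2-i}\quad(i\ge3).
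\end{equation}
Then, for every interval $I$ contained in the middle third of $I^*$,
\[
\sum_{m\in I\cap\Z}\psi(f(m))\lesssim_\epsilon\mu^{\kappa+\epsilon}.
\]
\end{theorem}

No condition is imposed on $f'$. This is why the slope $\pi^{-1}\arccos(r/R)$ plays no role in Theorem \ref{main}. The case $M\asymp\mu$ has the following consequence.

\begin{corollary}\label{circle}
For $x\ge1$ we have $\#\{(a,b)\in\Z^2:a^2+b^2\le x\}=\pi x+O_\epsilon(x^{57/184+\epsilon})$.
\end{corollary}

Let us describe the proof when $M=\mu$. Expand $\psi$ in a Fourier series. The frequencies of size $H$ contribute $O((\mu H)^{1/2})$ by the second derivative test. Our main estimate, Proposition \ref{high}, leads to the bound $\mu^{2/3}H^{-1/6}$ for the high frequencies. As in the method of Bombieri and Iwaniec \cite{BI} and Iwaniec and Mozzochi \cite{IM}, we cut the curve into nearly parabolic arcs. We regard each arc as one fixed parabola together with a point of the space $X$ of affine lattices, and we bound a twelfth moment over $X$.

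Decoupling was brought into this circle of problems by Bourgain \cite{Bou} and Bourgain and Watt \cite{BW}, and \cite{LY,CGZZ} use estimates for the cone in $\R^3$. Our observation is that three area-preserving motions of the lattice (a translation, a diagonal map and a shear) change the phase by multiples of $t$, $t^2$ and $t^3$, where $t$ is the slope. Since these motions preserve the measure on $X$, the $L^{12}$ decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} can be applied again at every scale. Iteration in small steps goes back to Pramanik and Seeger \cite{PS}, and our weights are modelled on refined decoupling \cite{GIOW,CLPY}.

For the low frequencies we follow Heath-Brown's method \cite{HB} in the two-variable form of \cite{CGZZ}, which expands the phase to degree six. We use Wang's large sieve inequality \cite{Wang}, which rests on work of Jeong and Oh \cite{JO}. The new ingredient here is a count of close pairs that does not need an explicit phase. The resulting bound $\mu^{181/330}H^{83/330}$ meets $\mu^{2/3}H^{-1/6}$ at $H=\mu^{13/46}$. Without \cite{JO,Wang} our argument still gives the exponent $71/114<293/470$; see Remark \ref{fallback}.

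The moment bound is proved in Section \ref{secmoment} and the exponential sum estimates in Section \ref{secsums}. Theorem \ref{round} is deduced in Section \ref{secround} and Theorem \ref{main} in Section \ref{secweyl}. The appendix states the analytic results that we quote.

\emph{Notations:} We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Implied constants may depend on $d,r,R,\epsilon$, on the constants in \eqref{hyp}, and on orders of differentiation or decay. We put $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. We assume throughout that $\epsilon$ is small and $\mu$ is large.

\section{A twelfth moment on the space of affine lattices}\label{secmoment}

\subsection{Affine lattices}
For $\xi=(h,j)$ and $p=(x,y)$ put $\xi\wedge p=hy-jx$. We call $j/h$ the slope of $\xi$. Let $X$ be the space of translates $\cL=\Lambda+b$ of lattices $\Lambda\subset\R^2$ of covolume one. It carries a probability measure invariant under all maps $\sigma p=gp+p_0$ with $g\in SL_2(\R)$ and $p_0\in\R^2$. For $A\in C_c^\infty(\R^2\setminus\{0\})$ put $\widehat A(p)=\int A(\xi)e(-\xi\wedge p)\,d\xi$ and
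\[
F[A](\cL)=\sum_{\xi\in\Lambda}A(\xi)e(-\xi\wedge b)=\sum_{p\in\cL}\widehat A(p).
\]
The second equality is Poisson summation. From the definition,
\begin{equation}\label{cov}
F[A](\sigma^{-1}\cL)=F[A^\sigma](\cL),\qquad\text{where }A^\sigma(\xi)=A(g^{-1}\xi)e(\xi\wedge p_0).
\end{equation}
Parseval's identity in $b$ and Siegel's mean value formula \cite{Sie} give
\begin{equation}\label{siegel}
\int_X|F[A]|^2=\int_{\R^2}|A|^2.
\end{equation}

\begin{lemma}\label{boxes}
\textup{(i)} If the unit ball of a norm on $\R^2$ contains $n$ points of $\Lambda$, then any ball of radius $\rho\ge1$ contains $O(\rho^2n)$ points of any translate of $\Lambda$.

\textup{(ii)} Let $0<b\le1/2$ and $0<a\le1/b$. For $t\in(b/a)\Z$ with $|t|\lesssim1$, let $n_t$ be the number of $(x,y)\in\Z^2$ with $|x|\le a$ and $|y-tx|\le b$. Then $n_t\lesssim1+\ell_t$, where $\ell_t\ge0$ and $\sum_t\ell_t^2\lesssim a^2\log(2+a)$.
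\end{lemma}

\begin{proof}
For (i), cover the ball by $O(\rho^2)$ balls of radius $1/2$ and take differences of points in each of them.

For (ii), two lattice points in the box of half the size have determinant at most $ab/2<1$ in modulus. So the lattice points in that box are $0,\pm v,\dots,\pm\ell_tv$ for some $v$, and $n_t\lesssim1+\ell_t$ by (i). If $\ell_t\ge\ell\ge1$, then $1\le|v_1|\le a/\ell$ and $|t-v_2/v_1|\le b/(\ell|v_1|)$. Given $v_1$, there are $O(|v_1|)$ choices of $v_2$ and then $O(a/(\ell|v_1|))$ choices of $t$. Hence $\#\{t:\ell_t\ge\ell\}\lesssim a^2/\ell^2$. Multiply by $\ell$ and sum over $\ell\le a$.
\end{proof}

\subsection{The parabola and its weights}\label{subweights}
Let
\[
\mu^{19/20}\le\varrho\le\mu,\qquad\mu^{1/4}\le H\le\mu^{1/2},\qquad\phi=(\mu H)^{-1/3},\qquad\Delta=\lceil\mu^\epsilon\rceil.
\]
We write $A\lessapprox B$ if $A\lesssim\Delta^CB$ with an absolute constant $C$. Put
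\[
\phi_*=\max\big\{H^{-2},\ \Delta^4(\varrho H)^{-1/2}\big\}.
\]
We speak of Case I if $\phi_*=H^{-2}$, and of Case II otherwise. In both cases $\phi/\phi_*\ge\mu^{1/20}$. Fix a large constant $C_1$. Choose $\phi_0\in[\phi_*,\Delta\phi_*)$ and an integer $i_0$ with $\Delta^{i_0}\phi_0=C_1\phi$. Then $\Delta^{i_0}\le\mu$, so $i_0\le1/\epsilon$. We have
\[
V_0:=H^2\phi_0\ge1,\qquad T_0:=\varrho H\phi_0^2\ge\Delta^8.
\]
Moreover $V_0\le\Delta$ in Case I, and $T_0\le\Delta^{10}$ in Case II.

For a slope $t$ define the norm $|(x,y)|_t=\max\{H\phi_0|x|,H|y-tx|\}$. For $\cL=\Lambda+b$ and $P\in\R^2$ put
\[
\fn_t=\#\{p\in\Lambda:|p|_t\le1\}\ge1,\qquad\fd_t=\min_{p\in\cL}|p-P|_t,
\]
and
\begin{equation}\label{weight}
W(\cL;t,P)=V_0^2\,\fn_t^2\,(1+\fd_t/T_0)^{-N_0}+\mu^{-10}\fn_t^3.
\end{equation}
Here $N_0=0$ in Case I and $N_0=\lceil10/\epsilon\rceil$ in Case II. The last term only serves to absorb negligible errors in the cusp of $X$.

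\begin{lemma}\label{stable}
Let $\sigma$ have linear part $g\in SL_2(\R)$. If $|gp|_{t'}\asymp|p|_t$ for all $p$, and $|\sigma P-P'|_{t'}\lesssim T_0$, then $W(\sigma^{-1}\cL;t,P)\asymp W(\cL;t',P')$.
\end{lemma}

\begin{proof}
The two values of $\fn$ are comparable by Lemma \ref{boxes}(i). The two values of $T_0+\fd$ are comparable by the triangle inequality.
\end{proof}

Let $P(t)=(\varrho t,\varrho t^2/2)$ be the point of slope $t$ on the parabola $y=x^2/(2\varrho)$. If $\xi=(h,j)$ has slope $t$, then $\xi\wedge P(t)=-\varrho ht^2/2$. Fix $\omega_0\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/C_1,C_1]$. Fix $\chi\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\chi(\cdot-n)=1$. A \emph{block} is a finite set $\tau$ of consecutive points of $\phi_0\Z$. For a block $\tau$ we define
\[
A_\tau(\xi)=\omega_0\Big(\frac hH\Big)\sum_{\theta\in\tau}\chi\Big(\frac{t-\theta}{\phi_0}\Big)e\Big(-\frac{\varrho ht^2}{2}\Big),\qquad t=\frac jh,
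\]
\[
F_\tau=F[A_\tau],\qquad W_\tau(\cL)=\sum_{\theta\in\tau}W(\cL;\theta,P(\theta)).
\]

\begin{proposition}\label{moment}
If $\cT$ is a block of $\Delta^{i_0}$ points, then
\[
\int_X|F_\cT|^{12}\,W_\cT^{-5}\lessapprox H^2\phi.
\]
\end{proposition}

\begin{proof}
Write $\omega_0$ as a sum of $O(\Delta^3)$ functions, each supported within $\Delta^{-3}$ of a point $h_0\asymp1$ and having $i$th derivative $O(\Delta^{3i})$. At the cost of a factor $\Delta^{O(1)}$ we may replace $\omega_0$ by one of these functions.

The map $\pi_\theta(x,y)=(x,y+\theta x)+P(\theta)$ sends $P(t)$ to $P(t+\theta)$. For $\theta\in\phi_0\Z$ we have $F_\tau(\pi_\theta^{-1}\cL)=F_{\tau+\theta}(\cL)$ by \eqref{cov}, and likewise for $W_\tau$. So the integral $\int_X|F_\tau|^{12}W_\tau^{-5}$ has the same value $\mathcal J_i$ for all blocks of $\Delta^i$ points. We shall prove
\begin{equation}\label{rec}
\mathcal J_0\lessapprox V_0,\qquad\mathcal J_i\lesssim\Delta^{1+12\epsilon}\mathcal J_{i-1}+\mu^{-100}\quad(1\le i\le i_0).
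\end{equation}
Since $i_0\le1/\epsilon$, this gives $\mathcal J_{i_0}\lessapprox\Delta^{i_0}V_0=C_1H^2\phi$, as required.

\emph{Step 1: the finest scale.} Let $\tau=\{0\}$. On the support of $A_\tau$ we have $|\xi|_0\lesssim V_0$. In Case I, Lemma \ref{boxes}(i) gives $|F_\tau|\lesssim V_0^2\fn_0$.

In Case II, the derivatives of order $i$ of $A_\tau$ in the variables $h/H$ and $j/(H\phi_0)$ are $O(T_0^i)$. Hence $|\widehat{A_\tau}(p)|\lesssim V_0(1+|p|_0/T_0)^{-N}$ for every $N$. Summing over $p\in\cL$ with Lemma \ref{boxes}(i), we get $|F_\tau|\lesssim V_0T_0^2\fn_0(1+\fd_0/T_0)^{-N_0}$.

In both cases $|F_\tau|^2\lessapprox W_\tau$. By \eqref{siegel}, $\mathcal J_0\lessapprox\int_X|F_\tau|^2\lesssim V_0$.

\emph{Step 2: a family of motions.} Let $i\ge1$, $\ell=\Delta^i\phi_0$, $\tau=[0,\ell)\cap\phi_0\Z$ and $T=\varrho H\ell^2\ge T_0$. Put
\begin{equation}\label{gac}
g_{a,c}(x,y)=(ax-cy/a,\ y/a),\quad\text{so that}\quad g_{a,c}^{-1}(h,j)=((h+cj)/a,\ aj).
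\end{equation}
For $s\in\R^3$ with $|s|\le\Delta^4$ define
\[
\sigma_sp=g_{a,c}\,p-\Big(\frac{s_1}{H\ell},0\Big),\qquad a^3=1-\frac{2s_2}{T},\qquad c=\frac{2s_3}{T\ell}.
\]
Let $\rho=\Delta^4/T$. Then $|a-1|+|c|\ell\lesssim\rho$ and $\rho\le\rho\ell/\phi_0\le\Delta^4/T_0\le\Delta^{-4}$.

If $p=(O(\alpha),O(\alpha\ell))$, then $g_{a,c}p-p=(O(\rho\alpha),O(\rho\alpha\ell))$. So $|g_{a,c}p-p|_\theta\lesssim\rho\alpha H\ell$ for $\theta\in\tau$. Taking $\alpha=|p|_\theta/(H\phi_0)$ gives $|g_{a,c}p-p|_\theta\lesssim\Delta^{-4}|p|_\theta$. Taking $p=P(\theta)$ and $\alpha=\varrho\ell$ gives $|\sigma_sP(\theta)-P(\theta)|_\theta\lesssim\Delta^4\le T_0$. By Lemma \ref{stable},
\begin{equation}\label{Wconst}
W_{\tau'}(\sigma_s^{-1}\cL)\asymp W_{\tau'}(\cL)\qquad\text{for every block }\tau'\subset\tau.
\end{equation}

\emph{Step 3: decoupling.} Split $\tau$ into $\Delta$ blocks $\tau'$ of $\Delta^{i-1}$ points. Fix $\cL$ and a nonzero, nonnegative $\eta\in C_c^\infty(\{|s|<1\})$. Put
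\[
G_{\tau'}(s)=\eta(s/\Delta^4)F_{\tau'}(\sigma_s^{-1}\cL)=\sum_{\xi\in\Lambda}e(-\xi\wedge b)\,\eta(s/\Delta^4)A_{\tau'}^{\sigma_s}(\xi).
\]
With $v=j/(h\ell)$, the phase of $A_{\tau'}^{\sigma_s}(\xi)$ is
\[
\frac hH\Big(s_1v-\frac T2\cdot\frac{a^3v^2}{1+c\ell v}\Big)
=\frac hH\Big(-\frac{Tv^2}2+s_1v+s_2v^2+s_3v^3-\frac{2s_3v^3(s_2+s_3v)}{T+2s_3v}\Big).
\]
Since $T\ge\Delta^8$, the last fraction has bounded derivatives of all orders in $s/\Delta^4$. The same holds for the two cutoffs in $A_{\tau'}^{\sigma_s}(\xi)$, because $\Delta^3\rho\le1$ and $\rho\ell/\phi_0\le1$.

Thus each term of $G_{\tau'}$ is $e\big((h/H)\,s\cdot(v,v^2,v^3)\big)$ times a function of $s/\Delta^4$ with bounded derivatives, supported in the unit ball. The term vanishes identically unless $h/H=h_0+O(\Delta^{-3})$ and $v$ lies within $O(1/\Delta)$ of $\tau'/\ell$. Such $\xi$ have $|\xi|_0\lesssim H^2\ell\le\mu$, so there are $O(\mu^2\fn_0)$ of them.

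Truncate the Fourier transform of each term smoothly to the ball of radius $\Delta^{-3}$ about $(h/H)(v,v^2,v^3)$. This changes the term by $O(\Delta^{-N})$ in $L^{12}(\R^3)$, for any $N$. After a dilation by $h_0$, Lemma \ref{dec} applies to the truncated functions. We obtain
\[
\Big\|\sum_{\tau'}G_{\tau'}\Big\|_{12}\lesssim\Delta^\epsilon\Big(\sum_{\tau'}\|G_{\tau'}\|_{12}^2\Big)^{1/2}+\mu^{-100}\fn_0.
\]
H\"older's inequality gives
\[
\Big(\sum_{\tau'}\|G_{\tau'}\|_{12}^2\Big)^6\le W_\tau(\cL)^5\sum_{\tau'}\|G_{\tau'}\|_{12}^{12}\,W_{\tau'}(\cL)^{-5}.
\]
Divide by $W_\tau(\cL)^5\ge\mu^{-50}\fn_0^{15}$ and use \eqref{Wconst}. This yields
\begin{multline*}
\int\eta(s/\Delta^4)^{12}\,\frac{|F_\tau|^{12}}{W_\tau^5}(\sigma_s^{-1}\cL)\,ds\\
\lesssim\Delta^{12\epsilon}\sum_{\tau'}\int\eta(s/\Delta^4)^{12}\,\frac{|F_{\tau'}|^{12}}{W_{\tau'}^5}(\sigma_s^{-1}\cL)\,ds+\mu^{-100}.
\end{multline*}
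Now integrate over $\cL\in X$. Every $\sigma_s$ preserves the measure, so the second bound in \eqref{rec} follows.
\end{proof}

\section{Double exponential sums}\label{secsums}

In this section $f$, $I$ and $I^*$ are as in Theorem \ref{round}. Put
\[
\varrho=(\mu M)^{1/2},\qquad\delta=(M/\mu)^{1/2},\qquad\text{so that }\varrho=\mu\delta,\quad M=\varrho\delta.
\]
We assume that $f''>0$, $|f'|\lesssim1$ and $\delta\ge\mu^{-1/20}$. For $t\in f'(I^*)$ define $x_t$ by $f'(x_t)=t$, and put
\[
u(t)=f(x_t)-tx_t,\qquad\Gamma(t)=(x_t,f(x_t))=(-u'(t),\,u(t)-tu'(t)).
\]
By \eqref{hyp},
\begin{equation}\label{ubounds}
-u''\asymp\varrho,\qquad|u^{(i)}|\lesssim\varrho\,\delta^{2-i}\quad(i\ge3).
\end{equation}
The interval $\cI=f'(I)$ lies at distance $\gtrsim\delta$ from the endpoints of $f'(I^*)$.

Let $\omega$ be a smooth function supported in $[1/2,2]$ with bounded derivatives. For $1\le H\le\mu^{1/2}$ we study
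\[
\cE(H)=\sum_{h}\frac{\omega(h/H)}{h}\sum_{m\in I\cap\Z}e(hf(m)).
\]
Apply Lemma \ref{vdc} to the inner sum and put $\omega_1(x)=x^{-3/2}\omega(x)$. Then
\begin{equation}\label{dual}
|\cE(H)|\lesssim\varrho^{1/2}H^{-3/2}|S|+\mu^{1/2},
\end{equation}
where
\[
S=\sum_{\substack{(h,j)\in\Z^2\\ t=j/h\in\cI}}\omega_1\Big(\frac hH\Big)\Big|\frac{u''(t)}{\varrho}\Big|^{1/2}e(hu(t)).
\]

\subsection{High frequencies}
Let $\mathcal N(\eta)=\#\{m\in I\cap\Z:\|f(m)\|\le\eta\}$. We keep the notation of Subsection \ref{subweights}.

\begin{proposition}\label{high}
For $\mu^{1/4}\le H\le\mu^{1/2}$,
\[
|\cE(H)|\lessapprox(\mu H)^{1/4}\Big(\frac\varrho H+\mathcal N\Big(\frac{\Delta^{13}}H\Big)\Big)^{5/12}+\mu^{1/2}.
\]
\end{proposition}

\begin{proof}
For $\beta\in\phi\Z$, let $S_\beta$ be the sum $S$ with the factor $\chi((t-\beta)/\phi)$ inserted. Let $C_2$ be a constant that is large in terms of $C_1$. We keep only those $\beta$ for which $[\beta-C_2\phi,\beta+C_2\phi]\subset\cI$. The others contribute $O(H^2\phi+H)$ to $S$, and hence $O(\mu^{1/2})$ to \eqref{dual}. Let $\cT$ be a block of $\Delta^{i_0}$ points whose midpoint is within $\phi_0$ of $0$.

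\emph{Step 1: comparison with the parabola.} Fix $\beta$, and let
\begin{equation}\label{cell}
|t'-\beta|<\phi/2,\qquad|a-1|\le\phi,\qquad|c|\le1.
\end{equation}
Put $\alpha=|u''(t')/\varrho|^{1/3}\asymp1$. With $g_{a,c}$ as in \eqref{gac}, define
\[
g=\begin{pmatrix}1&0\\t'&1\end{pmatrix}\begin{pmatrix}\alpha&0\\0&1/\alpha\end{pmatrix}g_{a,c},\qquad\sigma p=gp+\Gamma(t').
\]
Let $\xi=(h,j)$ have slope $t=t'+w$. Then
\[
g^{-1}\xi=\Big(\frac{h(1+c\alpha^2w)}{a\alpha},\ a\alpha hw\Big).
\]
If $C_1$ is large, it follows that $A_\cT^\sigma(\xi)=e(hu_\sigma(t))$ whenever $H/2\le h\le2H$ and $|t-\beta|\le\phi$, where
\[
u_\sigma(t)=u(t')+u'(t')w+\frac{u''(t')}2\cdot\frac{a^3w^2}{1+c\alpha^2w}.
\]
We have $\mu\phi^3=1/H$ and $\phi\le\delta$. So \eqref{ubounds} and Taylor's formula give
\begin{equation}\label{close}
|(u-u_\sigma)^{(i)}(t)|\lesssim H^{-1}\phi^{-i}\qquad(i\ge0,\ |t-\beta|\le C_2\phi).
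\end{equation}
Therefore the summand of $S_\beta$ equals $B(\xi)A_\cT^\sigma(\xi)$, where $B$ has bounded support and bounded derivatives in the variables $h/H$ and $(j-\beta h)/(H\phi)$. Hence
\[
|\widehat B(p)|\lesssim H^2\phi\,(1+|p|^*_\beta)^{-N},\qquad|(x,y)|_\beta^*:=\max\{H\phi|x|,H|y-\beta x|\}.
\]
By Fourier inversion and \eqref{cov},
\[
S_\beta=\int\widehat B(p)\,F_\cT\big(\sigma^{-1}(\Z^2-p)\big)\,dp.
\]
Here $|F_\cT|\lesssim H^2$ and $\|\widehat B\|_1\lesssim1$. So H\"older's inequality gives
\begin{equation}\label{sobolev}
|S_\beta|^{12}\lesssim H^2\phi\int_{|p|^*_\beta\le\Delta}\big|F_\cT\big(\sigma^{-1}(\Z^2-p)\big)\big|^{12}dp+\mu^{-100}.
\end{equation}

\emph{Step 2: comparison of the weights.} Put
\[
W_\beta^*=\sum_{\substack{\vartheta\in\phi_0\Z\\|\vartheta-\beta|\le C_2\phi/2}}W(\Z^2;\vartheta,\Gamma(\vartheta)).
\]
We claim that $W_\cT(\sigma^{-1}(\Z^2-p))\lesssim W_\beta^*$ when $|p|_\beta^*\le\Delta$.

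For $\theta\in\cT$, let $t''$ be the slope of $g(1,\theta)$, and let $\vartheta$ be a point of $\phi_0\Z$ nearest to $t''$. Then $|\vartheta-\beta|\le C_2\phi/2$, and the map $\theta\mapsto\vartheta$ is $O(1)$-to-one. Since $g$ and $g^{-1}$ are bounded, $|gp'|_\vartheta\asymp|p'|_\theta$ for all $p'$.

The point $\sigma P(\theta)$ is the point of slope $t''$ on the image of the parabola. It therefore equals $(-u_\sigma'(t''),u_\sigma(t'')-t''u_\sigma'(t''))$, and \eqref{close} gives $|\sigma P(\theta)-\Gamma(t'')|_\vartheta\lesssim1$. Also $|\Gamma(t'')-\Gamma(\vartheta)|_\vartheta\lesssim T_0$ and $|p|_\vartheta\lesssim\Delta$. The claim follows from Lemma \ref{stable}, applied to $\sigma$ followed by the translation by $p$.

\emph{Step 3: averaging.} Let $\Psi(g)$ be the mean of $|F_\cT|^{12}W_\cT^{-5}$ over the translates of the lattice $g^{-1}\Z^2$. Let $n_\beta=\#\{p\in\Z^2:|p|_\beta^*\le1\}$. By Lemma \ref{boxes}(i), the domain of integration in \eqref{sobolev} covers each point of $\R^2/\Z^2$ at most $O(\Delta^2n_\beta)$ times. Since $W_\beta^*\ge\mu^{-10}$, we get
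\[
\frac{|S_\beta|^{12}}{n_\beta(W_\beta^*)^5}\lessapprox H^2\phi\,\Psi(g)+\mu^{-50}.
\]
The left side does not depend on $(t',a,c)$. Average over the set \eqref{cell}, which has measure $\asymp\phi^2$, and sum over $\beta$. We have
\[
g=\begin{pmatrix}1&0\\t'&1\end{pmatrix}\begin{pmatrix}\alpha a&-\alpha c/a\\0&1/(\alpha a)\end{pmatrix}.
\]
So the map $(t',a,c)\mapsto g$ is injective on the union of the disjoint sets \eqref{cell}. Its image lies in a fixed compact subset of $SL_2(\R)$, and its Jacobian with respect to Haar measure is $\asymp1$. A compact set meets boundedly many translates of a fundamental domain for $SL_2(\Z)$. Proposition \ref{moment} now gives
\begin{equation}\label{sum12}
\sum_\beta\frac{|S_\beta|^{12}}{n_\beta(W_\beta^*)^5}\lessapprox H^2\phi\cdot\phi^{-2}\int_X|F_\cT|^{12}W_\cT^{-5}+1\lessapprox H^4.
\end{equation}

\emph{Step 4: the size of the weights.} By Lemma \ref{boxes}(ii) and $H^2\phi\ge1$,
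\begin{equation}\label{sumn}
\sum_\beta n_\beta^2\lessapprox\phi^{-1}+(H\phi)^{-2}\lesssim\phi^{-1}.
\end{equation}
Each $\vartheta$ occurs in $O(1)$ of the sums $W_\beta^*$. Since $\fn_\vartheta\lesssim H$, the last terms of \eqref{weight} contribute $O(1)$ in total. Apply Lemma \ref{boxes}(ii) with $a=(H\phi_0)^{-1}$ and $b=1/H$, and note that $V_0a=H$. This gives
\[
\sum_\beta W_\beta^*\lessapprox H^2+V_0^2\sum_\vartheta(1+\fd_\vartheta/T_0)^{-N_0}.
\]
In Case I the last term is $\lessapprox\phi_0^{-1}\le H^2$.

In Case II we have $V_0^2=T_0H^3/\varrho\lessapprox H^3/\varrho$, and the $\vartheta$ with $\fd_\vartheta>\Delta T_0$ contribute $O(1)$. If $\fd_\vartheta\le\Delta T_0$, there is $(m,y)\in\Z^2$ with
\[
|m-x_\vartheta|\le\Delta\varrho\phi_0,\qquad|y-f(m)|\lesssim\Delta^2T_0/H\le\Delta^{12}/H.
\]
Here $m\in I$, because $\vartheta$ is at distance at least $C_2\phi/2$ from the endpoints of $\cI$. Each $m$ arises from $O(\Delta)$ values of $\vartheta$. So in both cases
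\begin{equation}\label{sumW}
\sum_\beta W_\beta^*\lessapprox\frac{H^3}\varrho\,Z,\qquad Z:=\frac\varrho H+\mathcal N\Big(\frac{\Delta^{13}}H\Big).
\end{equation}

Finally, H\"older's inequality and \eqref{sum12}--\eqref{sumW} give
\begin{align*}
\sum_\beta|S_\beta|&\le\Big(\sum_\beta\frac{|S_\beta|^{12}}{n_\beta(W_\beta^*)^5}\Big)^{1/12}\Big(\sum_\beta W_\beta^*\Big)^{5/12}\Big(\sum_\beta n_\beta^{1/6}\Big)^{1/2}\\
&\lessapprox H^{1/3}\Big(\frac{H^3Z}{\varrho}\Big)^{5/12}(\mu H)^{1/6}.
\end{align*}
Multiplication by $\varrho^{1/2}H^{-3/2}$ yields $(\varrho H)^{1/12}(\mu H)^{1/6}Z^{5/12}$, and $\varrho\le\mu$.
\end{proof}

\subsection{Low frequencies}
We first treat phases close to $Kl^2/k$. A Farey dissection will then reduce the general case to this one.

\begin{lemma}\label{model}
There is an absolute constant $\epsilon_0>0$ with the following property. Let $U$ be real with $\|U(w)-w^2\|_{C^{20}([1/2,7])}\le\epsilon_0$. Let $L\gtrsim1$, $K\gtrsim L^{46/13}$ and $\gamma,c\in\R$. For each integer $l\ge1$ let $I_l\subset[L/2,2L]\cap[l/6,l]$ be an interval, possibly empty. Then
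\[
\Sigma:=\sum_l\Big|\sum_{k\in I_l\cap(\Z+\gamma l)}e\big(KkU(l/k)+ck\big)\Big|\lesssim K^{11/92+\epsilon}L^{3/2}.
\]
\end{lemma}

\begin{proof}
The trivial bound $O(L^2)$ suffices if $L$ is bounded or $K\ge L^{46/11}$. So we may assume that $L$ is large and that $\lambda:=K/L^5$ satisfies $L^{-3/2}\le\lambda\le L^{-4/5}$. Put
\[
J=\lfloor L^{3/22}\lambda^{-1/11}\rfloor,\qquad D=L^{2/11}\lambda^{-5/11}.
\]
Then $J\le L^{3/11}$ and $J\le D\le L^{19/22}$. One checks directly that
\begin{equation}\label{par}
\begin{gathered}
\lambda DJ^6\asymp L,\qquad\lambda D^3\asymp J^4,\qquad D\lesssim\lambda J^9,\\
J^{-4}\le\lambda D\le L^{-1/4},\qquad\lambda D^2\ge1.
\end{gathered}
\end{equation}
Let $\Phi(k,l)=KkU(l/k)+ck$ and $x_i=\partial_k^i\Phi/i!$. The points $n=(k,l)$ in $\Sigma$ belong to the lattice $\{(k,l):l\in\Z,\ k\in\Z+\gamma l\}$, and we may take $|\gamma|\le1$. Let $B$ be the number of pairs $(n,n')$ of these points with
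\begin{equation}\label{pairs}
|n-n'|\le2D,\qquad\|x_4(n)-x_4(n')\|\le J^{-4},\qquad|x_5(n)-x_5(n')|\le J^{-5}.
\end{equation}
In Steps 2--4 we shall show that
\begin{equation}\label{Bbound}
B\lesssim L^2.
\end{equation}

\emph{Step 1: the large sieve.} Replace $k$ by $k+s$ and average over $1\le s\le J$. This changes each inner sum in $\Sigma$ by $O(J)$. Since $|\partial_k^7\Phi|J^7\lesssim\lambda J^7/L\lesssim J/D\le1$, the Taylor remainder after degree six can be removed by partial summation. Hence
\[
\Sigma\lesssim LJ+\frac1J\max_{J'\le J}\sum_n\Big|\sum_{s\le J'}e\Big(\sum_{i=1}^6x_i(n)s^i\Big)\Big|.
\]
Divide the points $n$ among $O(L^2/D^2)$ squares of side $D$. On each square, $x_5$ varies by $O(\lambda D)$ and $x_6$ varies by $O(\lambda D/L)=O(J^{-6})$. Subtract their values at one point of the square, and absorb the resulting factors into the coefficients $b_s$ of Lemma \ref{sieve}.

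That lemma then applies with $\Theta\asymp\lambda D$, $\Xi\lesssim1$ and $N\lesssim D^2$. The numbers of close pairs in the squares have sum at most $B$. By concavity and \eqref{Bbound},
\[
\Sigma\lesssim LJ+L^{2+\epsilon}\big((\lambda/D)^{1/30}+D^{-1/10}\big).
\]
Since $\lambda D^2\ge1$, this is $\lesssim L^{2+\epsilon}(\lambda/D)^{1/30}=K^{8/165}L^{289/165+\epsilon}$. The lemma follows because $L\lesssim K^{13/46}$.

\emph{Step 2: normalization of the count.} The diagonal contributes $O(L^2)$ to $B$. Let $\bv=n'-n$ satisfy $V\le|\bv|<2V$, where $V$ is dyadic and $1\le V\le2D$. Write
\[
\varphi_\bv(n)=x_4(n+\bv)-x_4(n)=\lambda LV\,\fg(n/L;\bv/V).
\]
Since $\partial_kx_4=5x_5$, the conditions \eqref{pairs} imply
\begin{equation}\label{pairs2}
|\varphi_\bv(n)-j|\le J^{-4}\ \text{ for some }j\in\Z,\qquad|\partial_k\varphi_\bv(n)|\le5J^{-5}.
\end{equation}
The points $(x,y;w)=(n/L;\bv/V)$ lie in a fixed compact set on which $x,y>0$. Recall that $V/L\le2L^{-3/22}$. If $\epsilon_0$ is small and $L$ is large, then on a fixed neighbourhood of this set $\fg$ is as close as we wish in $C^{12}$ to
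\[
\fg_0(x,y;w)=w\cdot\nabla(y^2x^{-5})=2w_2yx^{-5}-5w_1y^2x^{-6}.
\]
We shall use twice that the Hessian of $x^ay^b$ is nonsingular when $ab(a+b-1)\ne0$. Let $C_3$ be a large constant.

\emph{Step 3: the case $V\le C_3J^{-5}/\lambda$.} The Hessian of $y^2x^{-5}$ is nonsingular, so $|\nabla\varphi_\bv|\asymp\lambda V\lesssim J^{-5}$. Hence $\|\varphi_\bv\|\lesssim J^{-4}$ on the unit disk about each point $n$ that satisfies \eqref{pairs2}. Comparing areas, we see that for each $\bv$ the number of such $n$ is
\[
\lesssim(1+\lambda LV)\,LJ^{-4}/(\lambda V).
\]
There are $O(V^2)$ vectors $\bv$. Summing over $V$ and using \eqref{par}, we obtain
\[
O\big(LJ^{-9}\lambda^{-2}+L^2J^{-14}\lambda^{-2}\big)=O(LD+L^2/J)=O(L^2).
\]

\emph{Step 4: the case $V>C_3J^{-5}/\lambda$.} Now \eqref{pairs2} gives $|\partial_x\fg|\le5/C_3$. So $(x,y;w)$ is close to the zero set of $\partial_x\fg_0$, which is given by $w_2=3w_1y/x$. On this set $|w_1|\asymp|w_2|\asymp1$, and
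\[
\fg_0=w_1y^2x^{-6},\qquad\partial_y\fg_0=-4w_1yx^{-6},\qquad\partial_x^2\fg_0=-30w_1y^2x^{-8}
\]
are bounded away from zero. The system $\partial_x\fg_0=0$, $\fg_0=z$ has the solution
\[
y=(3^{-6}/|z|)^{1/4}\,|w_2|^{3/2}|w_1|^{-5/4},
\]
whose Hessian in $w$ is nonsingular.

By compactness and the implicit function theorem, we may restrict $(x,y;w)$ to one of $O(1)$ small boxes, on a fixed enlargement of which the following statements hold.
\begin{itemize}
\item[(a)] $|\varphi_\bv|\asymp\lambda LV$ and $|\partial_k^2\varphi_\bv|\asymp\lambda_2:=\lambda V/L$.
\item[(b)] The function $k\mapsto\varphi_\bv(k,l)$ has one critical point. Its critical value $\Psi(\bv,l)$ satisfies $|\partial_l\Psi|\asymp\lambda V$.
\item[(c)] For each relevant $j$, the equation $\Psi(\bv,l)=j$ has the solution $l=LY_j(\bv/V)$. The function $Y_j$ is bounded in $C^{10}$, its gradient is injective, and $|\det\nabla^2Y_j|\asymp1$.
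\end{itemize}
Since $\lambda LV>C_3LJ^{-5}\ge C_3J^{-4}$, (a) shows that $|j|\asymp\lambda LV$. So there are $O(\lambda LV)$ relevant integers $j$.

Put $\eta_1=J^{-10}/\lambda_2$. By \eqref{par}, $\eta_1\gtrsim J^{-4}$. By (a), $|\varphi_\bv-\Psi|\asymp|\partial_k\varphi_\bv|^2/\lambda_2$, so \eqref{pairs2} forces $|\Psi-j|\lesssim\eta_1$. Fix $(\bv,l,j)$ with $\max\{|\Psi-j|,J^{-4}\}\asymp\eta$, where $J^{-4}\lesssim\eta\lesssim\eta_1$. The admissible $k$ lie in at most two intervals of length $O(J^{-4}(\lambda_2\eta)^{-1/2})$, and $J^{-4}(\lambda_2\eta)^{-1/2}\gtrsim J$. So the number of pairs in the present case is
\begin{equation}\label{BV}
\lesssim\sum_{\eta\ \mathrm{dyadic}}J^{-4}(\lambda_2\eta)^{-1/2}\sum_j\#\Big\{(\bv,l):|l-LY_j(\bv/V)|\lesssim\frac{\eta}{\lambda V}\Big\}.
\end{equation}

Let $\chi_1\ge0$ be a smooth majorant of the small box in $w$, supported in its enlargement. For an integer $m\ge1$, apply Poisson summation over the lattice of vectors $\bv$. By (c) and stationary phase, there are $O((mL/V)^2)$ integrals of size $O(V^2/(mL))$. The remaining integrals contribute $O(1)$ after integration by parts. Thus
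\[
\sum_\bv\chi_1(\bv/V)\,e\big(mLY_j(\bv/V)\big)\lesssim mL.
\]
Using the Fej\'er kernel, we deduce that for $0<\zeta\le1$
\[
\#\{(\bv,l):|l-LY_j(\bv/V)|\le\zeta\}\lesssim V^2\zeta+L/\zeta.
\]
For $\zeta>1$ this is trivial. The left side increases with $\zeta$, so it is $O(V^2\zeta+VL^{1/2})$ for every $\zeta>0$. The sum over $j$ in \eqref{BV} is therefore $O(V^2L\eta+\lambda V^2L^{3/2})$, and \eqref{BV} is
\[
\lesssim J^{-4}\lambda_2^{-1/2}\big(V^2L\eta_1^{1/2}+J^2\lambda V^2L^{3/2}\big)=L^2\Big(\frac V{\lambda J^9}+\frac{(\lambda V^3)^{1/2}}{J^2}\Big).
\]
By \eqref{par}, the sum of this over dyadic $V\le2D$ is $O(L^2)$. This proves \eqref{Bbound}.
\end{proof}

\begin{proposition}\label{low}
If $1\le H\le\varrho^{13/46}$, then $\cE(H)\lesssim\mu^{\kappa+\epsilon}$.
\end{proposition}

\begin{proof}
Let $Q=\lceil C_4\delta^{-1/2}\rceil$ with a large constant $C_4$. The points $(h,j)$ whose slope is a fraction with denominator at most $Q$ contribute $O(HQ)$ to $S$. Their contribution to \eqref{dual} is $O(\varrho^{1/2}Q)=O(\mu^{1/2})$.

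Consider a Farey interval of order $Q$ that meets $\cI$. Denote its endpoints by $a'/q'$ and $a''/q''$, where $q'\le q''$. Then $q''\asymp Q$, and the interval has length $1/(q'q'')$. Put $v_i=(q''+iq',a''+ia')$. The cones spanned by $v_i$ and $v_{i+1}$, $i\ge0$, cover all slopes in the interior of the interval. We assign each common boundary ray to one cone.

Fix a cone that contains a slope in $\cI$, and write $(q,a)=v_{i+2}=2v_{i+1}-v_i$. For $\xi=(h,j)$ in the cone, put $k=h/q$ and $l=|qj-ah|$. If $\xi=\alpha_1v_i+\alpha_2v_{i+1}$, then $l=2\alpha_1+\alpha_2$ and $(\alpha_1+\alpha_2)/3\le k\le\alpha_1+\alpha_2$. So $1\le l/k\le6$.

Since $(q,a)$ is primitive, the lattice points with a given $l$ correspond to $k\in\Z+\gamma l$, for some $\gamma$. Moreover, with a sign fixed on the cone,
\[
hu(j/h)=k\widetilde U(l/k),\qquad\widetilde U(w)=q\,u\big(a/q\pm w/q^2\big).
\]
We have $q^2\delta\ge C_4^2/4$. If $C_4$ is large, \eqref{ubounds} shows that $\widetilde U$ is defined on $[1/2,7]$ and equals an affine function minus $KU$. Here $K\asymp\varrho/q^3$, and $U$ is as in Lemma \ref{model}.

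Put $L=H/q$. The cone contributes nothing unless $L\gtrsim1$. Also $K\gtrsim L^{46/13}$, because $\varrho\ge H^{46/13}$ and $46/13>3$. For each $l$, the amplitude in $S$ has bounded variation in $k$. By partial summation and Lemma \ref{model}, the cone contributes to \eqref{dual} at most a constant times
\[
\varrho^{1/2}H^{-3/2}K^{11/92+\epsilon}L^{3/2}\lesssim\mu^\epsilon(\varrho/q^3)^\kappa.
\]
Since $3\kappa>1$, we have $\sum_{i\ge0}(q''+(i+2)q')^{-3\kappa}\lesssim Q^{2-3\kappa}/(q'q'')$. The Farey intervals that meet $\cI$ have total length $O(1)$. So the sum over all cones is
\[
\lesssim\mu^\epsilon\varrho^\kappa Q^{2-3\kappa}\lesssim\mu^{\kappa+\epsilon}\delta^{5\kappa/2-1}\le\mu^{\kappa+\epsilon}.\qedhere
\]
\end{proof}

\section{Estimates of rounding error sums}\label{secround}

\begin{proof}[Proof of Theorem \ref{round}]
We bound the finite quantity
\[
\mathcal D=\sup_{y\in\R}\Big|\sum_{m\in I\cap\Z}\psi(f(m)+y)\Big|.
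\]
It does not change if we replace $f$ by $-f$, or add an integer multiple of $m$ to $f(m)$. So we may assume that $f''>0$ and $|f'|\lesssim1$. The indicator function of $\|x\|\le\eta$ is at most $4\eta-\psi(x+2\eta)+\psi(x-2\eta)$. Hence, for $f$ and for each $f+y$,
\begin{equation}\label{near}
\mathcal N(\eta)\lesssim\eta M+\mathcal D.
\end{equation}

Let $\chi_2\ge0$ be smooth, supported in $[-1,1]$ and of integral one. Let $\psi_\eta$ be the convolution of $\psi$ with $\eta^{-1}\chi_2(\cdot/\eta)$. Since $\psi(x)-x$ is nonincreasing,
\[
\psi_\eta(x+\eta)-2\eta\le\psi(x)\le\psi_\eta(x-\eta)+2\eta.
\]
For $h\neq0$ the $h$th Fourier coefficient of $\psi_\eta$ is $-\widehat{\chi_2}(h\eta)/(2\pi ih)$. It is negligible for $|h|>\mu^\epsilon/\eta$, and the mean of $\psi_\eta$ is zero. A smooth dyadic partition in $h$ therefore gives, for $\mu^{-2/5}\le\eta\le1$,
\begin{equation}\label{fourier}
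\mathcal D\lesssim\eta M+1+\mu^\epsilon\sup|\cE(H)|.
\end{equation}
The supremum is over $1\le H\le\mu^\epsilon/\eta$, over the phases $f+y$, and over a family of weights $\omega$ with uniformly bounded derivatives.

Suppose first that $\delta<\mu^{-1/20}$. Take $\eta=\varrho^{-1/3}$. The second derivative test \cite[Theorem 2.2]{GK} gives $\cE(H)\lesssim M(H/\varrho)^{1/2}+\varrho^{1/2}$. Therefore
\[
\mathcal D\lesssim\mu^{2\epsilon}\big(\mu^{2/3}\delta^{5/3}+\mu^{1/2}\big)\lesssim\mu^{7/12+2\epsilon}.
\]

Now let $\delta\ge\mu^{-1/20}$ and take $\eta=\mu^{-2/5}$. The range $H\le\varrho^{13/46}$ is covered by Proposition \ref{low}. If $\varrho^{13/46}<H\le\mu^{2/5+\epsilon}$, then $H\ge\mu^{1/4}$. Proposition \ref{high} and \eqref{near} give
\[
|\cE(H)|\lessapprox\mu^{1/4}\varrho^{5/12}H^{-1/6}+(\mu H)^{1/4}\mathcal D^{5/12}+\mu^{1/2}
\lessapprox\mu^{2/3-13/276}+\mu^{7/20}\mathcal D^{5/12}.
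\]
Since $2/3-13/276=\kappa>3/5$, \eqref{fourier} becomes $\mathcal D\lessapprox\mu^\kappa+\mu^{7/20}\mathcal D^{5/12}$. It follows that $\mathcal D\lessapprox\mu^\kappa+\mu^{3/5}$. As $\epsilon$ is arbitrary, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{circle}]
By the classical decomposition of the disk into octants, the error term equals $-8\sum_{0\le m\le\sqrt{x/2}}\psi(\sqrt{x-m^2})+O(1)$. Split the range into $O(1)$ intervals, and apply Theorem \ref{round} with $M\asymp\mu=\sqrt x$.
\end{proof}

\begin{remark}\label{fallback}
Lemma \ref{sieve} comes from the recent preprints \cite{JO,Wang}, and it is used only in Lemma \ref{model}. One may instead apply Heath-Brown's sixth derivative test \cite[Theorem 1]{HB} to each inner sum of $\Sigma$. For $K\gtrsim L^2$ this gives
\[
\Sigma\lesssim L^{2+\epsilon}\big((K/L^5)^{1/30}+L^{-1/30}\big).
\]
With the ranges divided at $H=\varrho^{5/19}$, the rest of the argument is unchanged. It proves Theorems \ref{main} and \ref{round} with $71/114=0.622807\cdots$ in place of $\kappa$.
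\end{remark}

\section{Lattice counting and Weyl's law}\label{secweyl}

We treat balls and shells together, with $r=0$ for the ball. For $a>0$ put
\[
G_a(x)=\frac1\pi\Big(\sqrt{a^2-x^2}-x\arccos\frac xa\Big)\quad(|x|\le a),\qquad G_a(x)=0\quad(x>a).
\]
Let $G=G_R-G_r$, with $G_0=0$. For integers $n\ge0$ write $\nu=n+d/2-1$, and let $m_n^d$ be the dimension of the space of spherical harmonics of degree $n$ on $\R^d$. Define
\[
\mathscr L(\mu)=\sum_{\nu\le R\mu}m_n^d\,\big\lfloor\mu G(\nu/\mu)+c_\nu\big\rfloor,\qquad
c_\nu=\begin{cases}\frac12\mp\frac12,&\nu<r\mu,\\[2pt]\frac12\mp\frac14,&\nu\ge r\mu.\end{cases}
\]
The passage from eigenvalues to lattice points is due to Guo, Jiang, Wang and Yang. It holds for all radii.

\begin{proposition}[{\cite[Propositions 4.2, 4.6 and 4.7]{GJWY}}]\label{reduction}
Let $\mathscr D$ be $\mathbb B$ or $\mathbb S$. There is $\eta=\eta(\mu)$ with $0<\eta\lesssim\mu^{-2/5}$ such that
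\[
|\mathscr N_{\mathscr D}(\mu)-\mathscr L(\mu)|\le\mathscr L(\mu+\eta)-\mathscr L(\mu-\eta)+O\big(\mu^{d-2+3/5}\big).
\]
\end{proposition}

To compare notation, count the lattice points of \cite{GJWY} column by column. For the ball, $\mathscr L$ is their function $\mathscr Q_{\Omega_0}$. For the shell, $\mathscr L$ is the main term in their Proposition 4.6, up to $O(\mu^{d-2})$ from a possible column $\nu=r\mu$.

\begin{proof}[Proof of Theorem \ref{main}]
Insert $\lfloor x\rfloor=x-1/2-\psi(x)$ in the definition of $\mathscr L$.

We first evaluate the smooth part. For $d\ge4$ we have $m_n^d=2\nu^{d-2}/(d-2)!+O(\nu^{d-4})$. For $d=2,3$ this formula has no error term, except that $m_0^2=1$. The function $x^{d-2}\mu G(x/\mu)$ vanishes at $R\mu$, and its derivative has total variation $O(\mu^{d-2})$ on $[0,R\mu]$. The Euler--Maclaurin formula gives
\begin{align*}
\sum_{\nu\le R\mu}m_n^d\,\mu G(\nu/\mu)&=\frac{2\mu^d}{(d-2)!}\int_0^Rx^{d-2}G(x)\,dx+O(\mu^{d-2})\\
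&=\frac{(R^d-r^d)\mu^d}{2^d\,\Gamma(d/2+1)^2}+O(\mu^{d-2}).
\end{align*}
In the last step we integrated by parts twice and used $G_a''(x)=\pi^{-1}(a^2-x^2)^{-1/2}$; here $\Gamma$ is the gamma function. Next, $\sum_{\nu\le a\mu}m_n^d=2(a\mu)^{d-1}/(d-1)!+O(\mu^{d-2})$. Hence
\[
\sum_{\nu\le R\mu}m_n^d\Big(c_\nu-\frac12\Big)=\mp\frac{R^{d-1}+r^{d-1}}{2\,(d-1)!}\mu^{d-1}+O(\mu^{d-2}).
\]
These are the two main terms of \eqref{weyl}.

It remains to bound $\sum m_n^d\,\psi(\mu G(\nu/\mu)+c_\nu)$. The formula for $G_a''$ shows that
\[
|G_R''(x)|\asymp(R-x)^{-1/2},\qquad|G_R^{(i)}(x)|\lesssim(R-x)^{3/2-i}\qquad(-R/2\le x<R,\ i\geq3).
\]
If $r>0$, the function $G_R-G_r$ satisfies the same estimates on $[-r/2,r)$, with $r-x$ in place of $R-x$.

Consider separately the ranges $0\le\nu<r\mu$ and $r\mu\le\nu\le R\mu$. Apart from $O(1)$ terms, each is a union of $O(\log\mu)$ intervals of the following kind. The interval lies in the middle third of an interval $I^*$ of length $M\in[1,\mu]$, and the points of $I^*$ are at distance $\asymp M$ to the left of the right endpoint of the range. On $I^*$ take $f(n)=\mu(G_R-G_r)(\nu/\mu)$ for the first range and $f(n)=\mu G_R(\nu/\mu)$ for the second, and add the relevant constant $c_\nu$. Then $f$ satisfies \eqref{hyp}.

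The weights $m_n^d$ are nondecreasing in $n$ and of size $O(\mu^{d-2})$. By partial summation and Theorem \ref{round}, the sum is $O(\mu^{d-2+\kappa+\epsilon})$.

Thus $\mathscr L(\mu)$ equals the two main terms of \eqref{weyl} up to $O(\mu^{d-2+\kappa+\epsilon})$. In particular,
\[
\mathscr L(\mu+\eta)-\mathscr L(\mu-\eta)\lesssim\mu^{d-1-2/5}+\mu^{d-2+\kappa+\epsilon}.
\]
Since $\kappa>3/5$, Proposition \ref{reduction} completes the proof.
\end{proof}

\appendix
\section{Quoted estimates}

The first result is the decoupling theorem for the twisted cubic \cite{BDG}; see also \cite[Theorem 1.2]{GLYZ}.

\begin{lemma}\label{dec}
Let $\Delta\ge1$. Let $\{E\}$ be a boundedly overlapping family of intervals of length $\asymp1/\Delta$ in a fixed bounded interval. Suppose that the Schwartz function $G_E$ on $\R^3$ has Fourier transform supported within $O(\Delta^{-3})$ of $\{(v,v^2,v^3):v\in E\}$. Then
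\[
\Big\|\sum_EG_E\Big\|_{12}\lesssim_\epsilon\Delta^\epsilon\Big(\sum_E\|G_E\|_{12}^2\Big)^{1/2}.
\]
\end{lemma}

The second is van der Corput's transformation \cite[Lemma 3.6]{GK}. It is applied in \eqref{dual} with $\Phi=hf$ and $T=hM^2/\varrho$.

\begin{lemma}\label{vdc}
Let $\Phi$ be real on an interval $I$ of length at most $M$. Suppose that $\Phi''\asymp TM^{-2}$, $\Phi'''\lesssim TM^{-3}$ and $\Phi^{(4)}\lesssim TM^{-4}$. Define $x_j$ by $\Phi'(x_j)=j$. Then
\[
\sum_{m\in I\cap\Z}e(\Phi(m))=\sum_{j\in\Phi'(I)\cap\Z}\frac{e(\Phi(x_j)-jx_j+1/8)}{\sqrt{\Phi''(x_j)}}+O\Big(\frac M{\sqrt T}+\log\Big(2+\frac TM\Big)\Big).
\]
\end{lemma}

The third is the case of degree five of Wang's large sieve inequality \cite[Lemma 2.2]{Wang}, which is derived from \cite{JO}.

\begin{lemma}\label{sieve}
Let $J\ge1$ be an integer, $J^{-4}\le\Theta\le1/4$, $\Theta'\ge0$ and $\Xi=1+\Theta'J^6$. Consider $N$ points $x\in\R^6$, not necessarily distinct, with $|x_5|\le\Theta$ and $|x_6|\le\Theta'$. Let $B$ be the number of ordered pairs $(x,x')$ of them such that
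\[
\|x_i-x_i'\|\le J^{-i}\quad(1\le i\le4),\qquad|x_i-x_i'|\le J^{-i}\quad(i=5,6).
\]
If $|b_s|\le1$, then
\[
\sum_x\Big|\sum_{s=1}^Jb_s\,e\Big(\sum_{i=1}^6x_is^i\Big)\Big|\lesssim_\epsilon J^{1+\epsilon}\Big((\Xi\Theta B)^{1/30}N^{14/15}+(\Xi B)^{1/20}N^{9/10}\Big).
\]
\end{lemma}

\end{document}
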